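\documentclass[12pt]{article}
\usepackage[margin=23mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\title{On the Wulff problem in a convex container in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We minimize an anisotropic perimeter among the subsets of prescribed volume of a convex body in $\R^3$. For every surface tension, crystalline ones included, every container and every volume, we prove that there is a convex minimizer, that it is the only convex one up to translation, and that it is obtained by solving a Minkowski problem. For elliptic surface tensions there are no other minimizers. The proof rests on a sharp inequality between perimeter, volume and support function, and on the fact that the total mean curvature of a connected mean convex surface is at least that of its convex hull.
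\end{abstract}

\section{Introduction}

The classical \emph{Wulff problem} asks for the equilibrium shape of a crystal. Let $W$ be a convex body (a compact convex set with nonempty interior) with the origin in its interior. Its support function $\varphi=h_W$ is the \emph{surface tension}, and the energy of a set $E$ of finite perimeter is
$$
P_W(E)=\int_{\partial^*E}\varphi(\nu),
$$
where $\nu$ is the outer unit normal. In $\R^3$, Wulff's theorem states that
\begin{equation}\label{wulff}
P_W(E)\ge 3|W|^{1/3}|E|^{2/3},
\end{equation}
with equality only if $E$ is homothetic to $W$, see \cite{T,FM}. Throughout, sets which differ by a null set are identified. Here the crystal is confined to a container.

\begin{problem}[The Wulff problem in a convex container]\label{P}
Given convex bodies $W,\Omega\subset\R^3$ and $0<v<|\Omega|$, minimize $P_W(E)$ among the sets $E\subset\Omega$ with $|E|=v$.
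\end{problem}

\begin{rem}
If a homothetic copy of $W$ of volume $v$ fits into $\Omega$, then \eqref{wulff} solves the problem. Otherwise the crystal is pressed against the walls, and its shape is not explicit.
\end{rem}

The basic question is whether the solutions are convex. For the Euclidean perimeter it was studied by Stredulinsky and Ziemer \cite{SZ}. They proved convexity in the plane and, in higher dimensions, when a largest ball in $\Omega$ touches $\partial\Omega$ along a great circle. Rosales \cite{R} treated bodies of revolution. For general containers, convexity is known for volumes not smaller than that of the Cheeger set. This is due to Alter, Caselles and Chambolle \cite{ACC} in the Euclidean case and to Caselles, Chambolle, Moll and Novaga \cite{CCMN} in the anisotropic one. In that range the solutions minimize $P_W(E)-\mu|E|$ for some $\mu$, without any volume constraint. For smaller volumes this is no longer so.

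The question is also the hard wall case of a problem of Almgren, who asked whether a crystal in a convex potential is convex. The answer is positive in the plane, by McCann \cite{Mc} and De Philippis and Goldman \cite{DG}. In higher dimensions there are results for small mass \cite{FiM} and for large mass \cite{DG,LM}.

We treat all volumes in $\R^3$, with no symmetry assumption on $W$ or $\Omega$. Denote by $S_K$ the surface area measure of a convex body $K$. We call $W$ \emph{elliptic} if $\varphi(\xi)-\delta|\xi|$ is convex for some $\delta>0$. The Euclidean ball is elliptic.

\begin{thm}\label{main}
Let $W,\Omega\subset\R^3$ be convex bodies and let $0<v<|\Omega|$.
\begin{enumerate}[(i)]
\item Problem \ref{P} has a convex solution $E_v$. It has the form $E_v=r(C+W)$, where $r>0$, $C$ is a convex body, and $S_C-S_W$ is a nonnegative measure concentrated on $\{h_{E_v}=h_\Omega\}$.
\item The closed convex hull of any solution contains a translate of $E_v$. In particular, every convex solution is a translate of $E_v$.
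\item If $W$ is elliptic, then every solution is a translate of $E_v$.
\end{enumerate}
\end{thm}

To prove the theorem we replace the container by the pressure which it exerts. Let $\calM$ be the set of finite nonnegative Borel measures $m$ on $\Sp$ with $\int\xi\,dm(\xi)=0$. For $m\in\calM$ and a bounded set $E$ of finite perimeter and positive volume, put $h_E(\xi)=\operatorname{ess\,sup}_{x\in E}x\cdot\xi$ and
$$
B_m(E)=\int_{\Sp}h_E\,dm,\qquad F_{W,m}(E)=P_W(E)+B_m(E)-|E|.
$$
The functional $B_m$ is translation invariant and nonnegative. By Minkowski's theorem there is a convex body $C_m$ with
$$
S_{C_m}=S_W+m.
$$
We set
$$
K_m=C_m+W,\qquad \gamma(W,m)=2|C_m|+2|W|+\int_{\Sp}\varphi\,dm.
$$

\begin{thm}\label{ineq}
For every convex body $W\subset\R^3$, every $m\in\calM$ and every bounded set $E$ of finite perimeter and positive volume,
\begin{equation}\label{mainineq}
\max_{s>0}F_{W,m}(sE)\ge\gamma(W,m).
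\end{equation}
Equality holds for $E=K_m$, and in this case the maximum is attained only at $s=1$.
\end{thm}

For $m=0$ this is \eqref{wulff}. In the proof we analyse a minimizer of the left hand side, whose topology is not known in advance. The next result deals with this difficulty.

Call $W$ \emph{smooth} if $\varphi\in C^\infty(\R^3\setminus\{0\})$ and the restriction $T(\xi)$ of $D^2\varphi(\xi)$ to $\xi^\perp$ is positive definite for all $\xi\in\Sp$. For a surface with outer normal $\nu$ and shape operator $A=D\nu$, the anisotropic mean curvature is $H=\tr(T(\nu)A)$.

\begin{prop}\label{total}
Let $W$ be smooth and let $M\subset\R^3$ be a smooth closed connected embedded surface, of any genus, with $H>0$. Put $h_M(\xi)=\max_{x\in M}x\cdot\xi$. Then
\begin{equation}\label{totalineq}
\int_M H\varphi(\nu)\,d\calH^2\ge 2\int_{\Sp}h_M\,dS_W.
\end{equation}
\end{prop}

The right hand side is the total anisotropic mean curvature of the convex hull of $M$.

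Two ideas in the proofs come from earlier work. The two-point function in Lemma \ref{component}, and its use in the second variation, are due to De Philippis and Goldman \cite{DG}. Lemma \ref{hull} combines the principle that convex envelopes preserve differential inequalities \cite{ALL,CS} with Bonnet's observation that a surface of constant mean curvature has a parallel surface of constant Gauss curvature.

We use the following standard facts about compact convex sets, see \cite{S}. The mixed area measure is defined by $S_{K+L}=S_K+2S(K,L)+S_L$. It is nonnegative, and the mixed volume $V(K,L,N)=\frac13\int h_N\,dS(K,L)$ is symmetric in its three arguments.
\begin{enumerate}[(M1)]
\item A measure in $\calM$ which is not concentrated on a great circle is the surface area measure of a convex body, unique up to translation. If $C_j,C$ are convex bodies and $S_{C_j}\to S_C$ weakly, then suitable translates of $C_j$ converge to $C$.
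\item $\int h_L\,dS_K\ge3|L|^{1/3}|K|^{2/3}$.
\item The absolutely continuous part of $S_K$ has density $\det D^2h_K$, where $D^2h_K(\xi)$ is the Alexandrov Hessian restricted to $\xi^\perp$. The atom $S_K(\{\xi\})$ is the area of the face of $K$ with normal $\xi$.
\end{enumerate}
The letters $c,c'$ stand for positive constants which may differ from one occurrence to another.

Section 2 contains the proof of Proposition \ref{total}, Section 3 that of Theorem \ref{ineq}, and Section 4 that of Theorem \ref{main}. A lemma from Morse theory is proved in the Appendix.

Let us finally say what is not proved here. If $W$ is not elliptic, we do not exclude that nonconvex solutions exist besides $E_v$. Dimension three is used in an essential way in Proposition \ref{total} and Lemma \ref{hull}. The argument also needs the mean curvature of the free surface to be constant, so it does not answer Almgren's question for general convex potentials.

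\section{The total mean curvature of mean convex surfaces}

In this section $W$ and $M$ are as in Proposition \ref{total}, and $U$ is the compact region bounded by $M$. Since $H>0$, there is $R>0$ such that the larger eigenvalue of $A$ exceeds $1/R$ everywhere on $M$.

Call $\xi\ne0$ \emph{regular} if $\pm\xi/|\xi|$ are regular values of $\nu$. Almost every $\xi$ is regular. For such $\xi$ there are finitely many points $x$ with $\nu(x)=\xi/|\xi|$, and each of them is a \emph{peak} ($A>0$) or a \emph{saddle} ($\det A<0$). Each of these points moves smoothly with $\xi$. Its height $h_x(\xi)=x(\xi)\cdot\xi$ is $1$-homogeneous and has gradient $x(\xi)$, so that
\begin{equation}\label{branch}
D^2h_x(\xi)=|\xi|^{-1}A(x)^{-1}\quad\text{on }\xi^\perp.
\end{equation}
For regular $\xi\in\Sp$ put
$$
\Theta(\xi)=\sum_{\nu(x)=\xi}\sgn(\det A(x))\;x\cdot\xi.
$$

\begin{lemma}\label{minkowski}
We have $\int_MH\varphi(\nu)\,d\calH^2=2\int_{\Sp}\Theta\,dS_W$.
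\end{lemma}
\begin{proof}
Let $G=\det(T(\nu)A)$. For small $t$, the map $x\mapsto x+t\nabla\varphi(\nu(x))$ preserves normals and has Jacobian $J_t=1+tH+t^2G$. The volume enclosed by its image equals $\frac13\int_M(x\cdot\nu+t\varphi(\nu))J_t$, and the derivative of this volume equals $\int_M\varphi(\nu)J_t$. Comparing coefficients gives the Minkowski formula
$$
\int_MH\varphi(\nu)=2\int_MG\;x\cdot\nu.
$$
Now apply the area formula to $\nu$ and use $dS_W=\det T(\xi)\,d\xi$.
\end{proof}

Let $g$ be the first Betti number of $U$; homology is taken with real coefficients. For $\xi\in\R^3$ put $U_t=U\cap\{x\cdot\xi\ge t\}$ and
$$
\lambda_j(\xi)=\sup\{t:\ H_1(U_t)\to H_1(U)\text{ has rank at least }j\},\qquad \Lambda=\sum_{j=1}^g\lambda_j.
$$
If $g=0$, then $\Lambda=0$. Changing the height function by at most $\eps$ on $U$ changes $\lambda_j$ by at most $\eps$. Hence the $\lambda_j$ are Lipschitz in $\xi$, and they vary continuously when $U$ is moved by a diffeomorphism close to the identity. They are also positively $1$-homogeneous.

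\begin{lemma}\label{morse}
If $\xi\in\Sp$ is regular, then $\lambda_1(\xi),\dots,\lambda_g(\xi)$ are the heights of $g$ distinct saddles, and
$$
\Theta(\xi)\ge h_M(\xi)-\Lambda(\xi).
$$
\end{lemma}
\begin{proof}
We use Morse theory on the manifold with boundary $U$, see \cite{B}. The height function has no interior critical points. As $t$ decreases, the homotopy type of $U_t$ changes only at boundary points with outer normal $\xi$. A $0$-cell is attached at a peak and a $1$-cell at a saddle.

No $2$-cells are attached. Therefore $H_1(U_t)\to H_1(U)$ is injective and $\chi(U_t)=b_0(U_t)-b_1(U_t)$. The $\lambda_j$ are the heights of those saddles whose $1$-cell closes a loop. Since $\chi(U)=1-g$,
$$
\Theta(\xi)=\int_\R\big(\chi(U_t)-(1-g)1_{\{t<0\}}\big)\,dt=\int_\R\big(b_0(U_t)-1_{\{t<0\}}\big)\,dt-\Lambda(\xi).
$$
The last integral is at least $h_M(\xi)$, because $b_0(U_t)\ge1$ for $t\le h_M(\xi)$.
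\end{proof}

\begin{lemma}\label{concave}
The function $\xi\mapsto gR|\xi|-\Lambda(\xi)$ is convex on $\R^3$.
\end{lemma}

The proof is given in the Appendix.

\begin{proof}[Proof of Proposition \ref{total}]
By Lemmas \ref{minkowski} and \ref{morse}, it is enough to show that $\int\Lambda\,dS_W\le0$. By Lemma \ref{concave}, $gR|\xi|-\Lambda(\xi)$ is the support function of a compact convex set $L$.

Near a regular point, $\Lambda$ agrees at each point with one of finitely many smooth functions $\sum_{x\in I}h_x$, where $I$ is a set of $g$ saddles. Almost every point is a density point of one of these coincidence sets and a point of twice differentiability of $\Lambda$. At such a point the two Hessians agree. By \eqref{branch}, for almost every $\xi\in\Sp$,
$$
\tr\big(T^{-1}D^2\Lambda\big)=\sum_{x\in I}\tr\big(T^{-1}A(x)^{-1}\big)=\sum_{x\in I}\frac{H(x)}{\det(TA(x))}\le0.
$$
By (M3), the absolutely continuous part of $S(L,W)$ has density $\frac12\det T\,\tr(T^{-1}D^2h_L)$. It follows that $S(L,W)\ge gR\,S(\mathbb B,W)$, where $\mathbb B$ is the unit ball. By the symmetry of mixed volumes,
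$$
\int(gR-\Lambda)\,dS_W=\int\varphi\,dS(L,W)\ge gR\int\varphi\,dS(\mathbb B,W)=\int gR\,dS_W.
$$
This is the required inequality.
\end{proof}

\section{The isoperimetric inequality with a pressure term}

We write $P,B,F$ for $P_W,B_m,F_{W,m}$. For $p,w>0$ and $b\ge0$ put
$$
\Psi(p,b,w)=\max_{s>0}\,(s^2p+sb-s^3w).
$$
The maximum is attained only at the positive root $s$ of $2sp+b=3s^2w$. Hence $\Psi$ is smooth, with gradient $(s^2,s,-s^3)$. The left hand side of \eqref{mainineq} is
$$
F^*(E)=\Psi(P(E),B(E),|E|),
$$
which is invariant under translations and dilations of $E$.

\begin{lemma}\label{equality}
For $K=K_m$ we have $2P(K)+B(K)=3|K|$ and $F^*(K)=F(K)=\gamma(W,m)$.
\end{lemma}
\begin{proof}
Expanding $K=C_m+W$ gives $S_K-2S(K,W)=S_{C_m}-S_W=m$. Integrating $h_K$ against this identity gives $3|K|-2P(K)=B(K)$. Thus the maximum is attained at $s=1$, and $3F(K)=P(K)+2B(K)$. Integrating $\varphi$ instead gives $P(K)=2\int h_K\,dS_W+\int\varphi\,dm$. Therefore
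$$
3F(K)=2\int(h_{C_m}+\varphi)\,dS_{C_m}+\int\varphi\,dm=6|C_m|+6|W|+3\int\varphi\,dm.
$$
\end{proof}

In the next four lemmas we assume that
\begin{equation}\label{nice}
W\text{ is smooth},\qquad m=\sum_{i=1}^Nm_i\delta_{\nu_i}\in\calM,
\end{equation}
where $m_i>0$ and the $\nu_i$ are distinct and span $\R^3$.

\begin{lemma}\label{minimizer}
The functional $F^*$ has a minimizer $E$ which satisfies $2P(E)+B(E)=3|E|$ and has the following properties.
\begin{enumerate}[(a)]
\item $E$ is a bounded open set with $C^{1,1}$ boundary.
\item The sets $Z_i=\partial E\cap\{x\cdot\nu_i=h_E(\nu_i)\}$ are disjoint, and $\calH^2(Z_i)=m_i$.
\item The surface $\Sigma=\partial E\setminus\bigcup_iZ_i$ is smooth, and $H=1$ on $\Sigma$.
\item If $u$ is Lipschitz on $\partial E$, vanishes on $\bigcup_iZ_i$ and has zero mean, then
$$
Q(u):=\int_\Sigma\big(T(\nu)\nabla u\cdot\nabla u-\tr(T(\nu)A^2)\,u^2\big)\,d\calH^2\ge0.
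$$
\end{enumerate}
\end{lemma}
\begin{proof}
Take a minimizing sequence of sets of volume $1$. Both $P$ and $B$ are bounded along it. If $0$ and $x$ are density points of a set, then its value of $B$ is at least $\int(x\cdot\xi)_+\,dm\ge c|x|$. So, after translations, the sequence stays in a fixed ball. Since $P$ and $B$ are lower semicontinuous in $L^1$, a minimizer $E$ exists. We dilate it so that the maximum defining $F^*(E)$ is attained at $s=1$. Then $2P(E)+B(E)=3|E|$, and the gradient of $\Psi$ at the corresponding point is $(1,1,-1)$.

Let $\Pi=\bigcap_i\{x\cdot\nu_i\le h_E(\nu_i)\}$, and let $E'$ be a set which differs from $E$ only in a small ball. Since $\Pi$ is convex,
$$
P(E'\cap\Pi)\le P(E'),\qquad B(E'\cap\Pi)\le B(E),\qquad |E'\cap\Pi|\ge|E|-|E\setminus E'|.
$$
Minimality therefore gives $P(E)\le P(E')+c|E\setminus E'|$. In $\R^3$, a set with this property has $C^{1,\alpha}$ boundary. Indeed, its blow-ups minimize $P$, minimizers in $\R^3$ have no singular points \cite{SSA}, and the $\eps$-regularity theorem for almost minimizers applies \cite{DM}. As $\nu=\nu_i$ on $Z_i$, the compact sets $Z_i$ are disjoint.

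Let $X$ be a smooth vector field which equals a constant $a_i\nu_i$ near each $Z_i$. For small $t$, the map $x+tX(x)$ changes $B$ by exactly $t\sum m_ia_i$. Hence the first variation $\delta P$ satisfies
\begin{equation}\label{EL}
\delta P(X)+\sum_im_ia_i-\int_{\partial E}X\cdot\nu\,d\calH^2=0.
\end{equation}
Taking all $a_i=0$ and using elliptic regularity we get (c).

Near $Z_i$, the boundary is the graph, in the direction $-\nu_i$, of a function $f\ge0$ on the plane containing $Z_i$. By almost minimality its weak anisotropic mean curvature is bounded, so $f\in W^{2,q}_{\rm loc}$ for all $q<\infty$. Since $D^2f=0$ almost everywhere on $\{f=0\}$, we have
$$
a^{jk}(Df)\,\partial_{jk}f=1_{\{f>0\}},
$$
with H\"older continuous, uniformly elliptic coefficients. Harnack's inequality gives $f\le c\dist(\cdot,\{f=0\})^2$. The interior Schauder estimates in $\{f>0\}$ then bound $D^2f$, which proves (a).

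Thus $H=1_\Sigma$ almost everywhere on $\partial E$, and $\delta P(X)=\int_\Sigma X\cdot\nu$. Now \eqref{EL} reads $\sum m_ia_i=\sum a_i\calH^2(Z_i)$, which gives (b).

Finally, small deformations with compact support in $\Sigma$ do not change $B$. So $E$ minimizes $P$ among those which preserve the volume. The second variation formula \cite{KP} gives (d) for $u\in C_c^\infty(\Sigma)$, and the general case follows by density in $H^1$.
\end{proof}

We fix this minimizer $E$ and denote by $Y$ its closed convex hull. For $\xi\in\Sp$ let $Y_\xi$ be the face of $Y$ with normal $\xi$. The extreme points of $Y_\xi$ lie in $\partial E$, and $\nu=\xi$ on $Y_\xi\cap\partial E$. In particular,
\begin{equation}\label{faces}
\emptyset\ne Y_\xi\cap\partial E\subset\Sigma\qquad\text{for }\xi\notin\{\nu_1,\dots,\nu_N\}.
\end{equation}

\begin{lemma}\label{hull}
There is a convex body $D$ such that $Y=D+W$ and $S_D\ge S_W+m$. Moreover,
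$$
\int h_D\,dS_{C_m}\ge3|C_m|.
$$
\end{lemma}
\begin{proof}
Let $\xi\in\Sp\setminus\{\nu_1,\dots,\nu_N\}$ and $y\in Y_\xi\cap\partial E$. Write $A=A(y)$ and $T=T(\xi)$. Then $A\ge0$, so the eigenvalues $\kappa_1,\kappa_2$ of $TA$ are nonnegative, and $\kappa_1+\kappa_2=1$. Testing $h_Y$ with points of $\partial E$ near $y$ we get, for small $p,\eta\in\xi^\perp$,
\begin{equation}\label{support}
h_Y(\xi+\eta)\ge y\cdot(\xi+\eta)+p\cdot\eta-\tfrac12Ap\cdot p-o(|p|^2).
\end{equation}

Choose $p=T\eta$. Since $TAT\le T$, the function $h_Y-\varphi$ is bounded below at $\xi+\eta$ by a linear function minus $o(|\eta|^2)$, with equality at $\eta=0$. By homogeneity the same holds for increments in any direction. So $h_Y-\varphi$ is convex on every segment which misses the closed rays spanned by the $\nu_i$, and by continuity it is convex on $\R^3$. It is therefore the support function of a compact convex set $D$.

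Suppose in addition that $h_Y$ is twice differentiable at $\xi$. Then \eqref{support} gives
$$
\tfrac12D^2h_Y(\xi)\eta\cdot\eta\ge p\cdot\eta-\tfrac12Ap\cdot p\qquad\text{for all }p,\eta\in\xi^\perp.
$$
Hence $A$ is invertible and $D^2h_D(\xi)\ge A^{-1}-T\ge0$. Consequently
$$
\det D^2h_D(\xi)\ge\det T\;\frac{(1-\kappa_1)(1-\kappa_2)}{\kappa_1\kappa_2}=\det T.
$$
Since $W$ is strictly convex, the face of $D$ with normal $\nu_i$ is a translate of $Y_{\nu_i}$, which contains $Z_i$. So its area is at least $m_i$. By (M3), $S_D\ge S_W+m=S_{C_m}$. In particular $|D|>0$.

For the last claim we may assume $0\in D$. Then (M2) gives
$$
3|D|=\int h_D\,dS_D\ge\int h_D\,dS_{C_m}\ge3|D|^{1/3}|C_m|^{2/3}.
$$
So $|D|\ge|C_m|$, and the second inequality yields the claim.
\end{proof}

\begin{lemma}\label{component}
Some connected component $M$ of $\partial E$ has convex hull $Y$.
\end{lemma}
\begin{proof}
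We may assume that $\partial E$ is disconnected. We may also assume that no component lies in $\partial Y$, since such a component would be all of $\partial Y$. Following \cite{DG}, consider on $\partial E$ the function
$$
\sigma(x)=\max_{y\in Y}\,(y-x)\cdot\nu(x).
$$
It is Lipschitz and nonnegative, and it vanishes exactly on $\partial E\cap\partial Y$, which contains every $Z_i$. It is locally semiconvex on $\Sigma$. Let
$$
\calL u=\operatorname{div}(T(\nu)\nabla u)+\tr(T(\nu)A^2)\,u
$$
be the Jacobi operator on $\Sigma$. By translation invariance, $\calL(a\cdot\nu)=0$ for all $a\in\R^3$.

We claim that $\calL\sigma\ge0$. Fix $x\in\Sigma$ and choose coordinates with $x=0$ and $\nu(x)=e_3$, so that $\Sigma$ is locally a graph $\{(p,f(p))\}$. If $e_3$ is not one of the $\nu_i$, take $y\in Y_{e_3}\cap\Sigma$. Otherwise take $y$ in the relative interior of $Y_{e_3}$, which has positive area. In both cases $Y$ contains a smooth graph $\{y+(p,k(p))\}$ with $k(0)=0$ and $Dk(0)=0$, whose anisotropic mean curvature at $y$ is $1$ or $0$. Near $x$ we have
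$$
\sigma\ge\psi:=y\cdot\nu+(k-f)\,e_3\cdot\nu,
$$
with equality at $x$. Moreover,
$$
\calL\psi(x)=\tr\big(T(e_3)D^2(k-f)(0)\big)\in\{0,1\}.
$$
So $\calL\sigma\ge0$ wherever $\sigma$ is twice differentiable. By semiconvexity, this holds in the sense of distributions on $\Sigma$.

Write $\sigma=\sigma_1+\sigma_2$, where $\sigma_1$ is supported on one component of $\partial E$ and $\sigma_2$ on the others. Neither is identically zero. Testing $\calL\sigma_j\ge0$ with $(\sigma_j-\eps)_+$ and letting $\eps\to0$ gives $Q(\sigma_j)\le0$.

Choose $a>0$ so that $u=\sigma_1-a\sigma_2$ has zero mean. Then $Q(u)\le0$, so by Lemma \ref{minimizer}(d) $u$ minimizes $Q$ under this constraint. Hence $\calL u$ equals one and the same constant on all of $\Sigma$. This constant is nonnegative on the first component and nonpositive on the others. Thus $\calL\sigma=0$ on $\Sigma$. By the strong maximum principle, $\Sigma\cap\partial Y=\Sigma\cap\{\sigma=0\}$ is open in $\Sigma$. Being a surface contained in $\partial Y$, it is also open in $\partial Y$.

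Let $\xi\notin\{\nu_1,\dots,\nu_N\}$. By \eqref{faces}, $Y_\xi\cap\partial E$ is nonempty, open and closed in $Y_\xi$. So $Y_\xi\subset\partial E$, and $Y_\xi$ meets exactly one of the finitely many components of $\partial E$. For each component, the set of $\xi$ such that $Y_\xi$ meets it is closed. As $\Sp\setminus\{\nu_1,\dots,\nu_N\}$ is connected, a single component $M$ meets all these faces. Then $h_M=h_Y$.
\end{proof}

\begin{lemma}\label{area}
We have $P(E)\ge2\int h_Y\,dS_W+\int\varphi\,dm$.
\end{lemma}
\begin{proof}
Let $M$ be given by Lemma \ref{component}. It touches $\partial Y$, so $\nu$ is also the outer normal of the region bounded by $M$. By Lemma \ref{minimizer},
$$
P(E)-\int\varphi\,dm=\int_\Sigma\varphi(\nu)\ge\int_MH\varphi(\nu).
$$
It remains to show that \eqref{totalineq} holds for the $C^{1,1}$ surface $M$.

Let $X$ be a smooth vector field equal to $-|x|^2\nu_i$ near each $Z_i$, and let $M_\eps$ be the image of $M$ under $x+\eps X(x)$. The image of $Z_i$ lies on a convex paraboloid, so $H\ge c\eps$ almost everywhere on it. On the image of $\Sigma$ we have $H\ge1-c'\eps$, because $A$ is bounded. Thus $H\ge c\eps$ almost everywhere on $M_\eps$ when $\eps$ is small.

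Write $M_\eps$ as a $C^{1,1}$ graph over a nearby smooth surface, and mollify the graph function using a partition of unity. The curvature $H$ is affine in the second derivatives, with coefficients depending continuously on the lower order terms. Hence the mollified surfaces eventually have $H\ge c\eps/2$, and Proposition \ref{total} applies to them. They converge to $M_\eps$ in $C^1\cap W^{2,1}$, so \eqref{totalineq} holds for $M_\eps$. Now let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ineq}]
The statement about $K_m$ is Lemma \ref{equality}. Assume first \eqref{nice}, and let $E$ be the minimizer above. Since $2P(E)+B(E)=3|E|$, Lemmas \ref{area} and \ref{hull} give
\begin{align*}
3F^*(E)=P(E)+2B(E)&\ge2\int h_Y\,d(S_W+m)+\int\varphi\,dm\\
&=2\int h_D\,dS_{C_m}+6|W|+3\int\varphi\,dm\;\ge\;3\gamma(W,m).
\end{align*}
This proves \eqref{mainineq} for all sets when \eqref{nice} holds.

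In the general case, approximate $W$ by smooth bodies in the Hausdorff metric. To approximate $m$, divide $\Sp$ into small Borel cells. For each cell $\omega$ with $m(\omega)>0$, put the mass $|z_\omega|$ at $z_\omega/|z_\omega|$, where $z_\omega=\int_\omega\xi\,dm$. Then add equal small masses at $\pm e_1,\pm e_2,\pm e_3$. These measures are as in \eqref{nice} and converge weakly to $m$. For a fixed set, both sides of \eqref{mainineq} pass to the limit, the right one by (M1).
\end{proof}

\section{The Wulff problem in a convex container}

From now on $W$ is an arbitrary convex body with the origin in its interior. We begin with two known facts, whose short proofs we recall.

\begin{lemma}\label{derivative}
Let $C,C^t$ be convex bodies with $S_{C^t}=S_C+t\eta+o(t)$ in total variation as $t\to0^+$, where $\eta$ is a signed measure. Then
$$
2|C^t|\ge2|C|+t\int h_C\,d\eta-o(t).
$$
\end{lemma}
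\begin{proof}
By (M1) we may assume $C^t\to C$. By (M2),
$$
3|C^t|=\int h_{C^t}\,dS_{C^t}\ge3|C^t|^{1/3}|C|^{2/3}+t\int h_C\,d\eta-o(t).
$$
Divide by $3|C^t|^{1/3}$ and raise to the power $3/2$.
\end{proof}

In particular, if $m\in\calM$ and either $\eta\in\calM$ or $\eta=-m$, then
\begin{equation}\label{dm}
\gamma(W,m+t\eta)\ge\gamma(W,m)+t\int h_{K_m}\,d\eta-o(t)\qquad\text{as }t\to0^+.
\end{equation}

\begin{lemma}\label{contain}
If $K,L$ are convex bodies and $B_\eta(K)\le B_\eta(L)$ for all $\eta\in\calM$, then $L$ contains a translate of $K$.
\end{lemma}
\begin{proof}
Choose $a\in\R^3$ which minimizes $\max_{\xi\in\Sp}(h_K(\xi)+a\cdot\xi-h_L(\xi))$. The origin lies in the convex hull of the set of maximizing $\xi$, since otherwise moving $a$ would lower the maximum. So this set carries a probability measure $\eta\in\calM$. The maximum equals $B_\eta(K)-B_\eta(L)\le0$, that is, $K+a\subset L$.
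\end{proof}

The next lemma selects the pressure which corresponds to the container.

\begin{lemma}\label{pressure}
There are $m\in\calM$, $r>0$ and a translate $E_v$ of $rK_m$ such that $E_v\subset\Omega$, $|E_v|=v$ and $B_m(E_v)=B_m(\Omega)$.
\end{lemma}
\begin{proof}
Assume that $0$ is an interior point of $\Omega$. For $m\in\calM$ put
$$
G(r,m)=\frac vr+r^2\gamma(W,m)-rB_m(\Omega),\qquad G_*(m)=\min_{r>0}G(r,m).
$$
As $G$ is strictly convex in $r$, the minimum is attained at a single point $r(m)$. By (M1), $r(m)$ and $G_*(m)$ are weakly continuous in $m$.

The number $\beta=B_m(\Omega)$ is comparable to the mass of $m$. By (M2),
$$
|C_m|\le|\Omega|^{-1/2}\Big(\frac{\beta+\int h_\Omega\,dS_W}{3}\Big)^{3/2}.
$$
Choosing $r=(3|\Omega|/\beta)^{1/2}$ we obtain
$$
G_*(m)\le\Big(\frac{\beta}{3|\Omega|}\Big)^{1/2}(v-|\Omega|)+O(1)\to-\infty\qquad\text{as }\beta\to\infty.
$$
So $G_*$ attains its maximum at some $m\in\calM$. Put $r=r(m)$ and $K=K_m$.

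Let $\eta\in\calM$ or $\eta=-m$, and let $r_t=r(m+t\eta)$. Since $r_t\to r$ and $G(r_t,m)\ge G_*(m)$, \eqref{dm} gives
$$
G_*(m)\ge G(r_t,m+t\eta)\ge G_*(m)+tr\int(rh_K-h_\Omega)\,d\eta-o(t).
$$
Hence $B_\eta(rK)\le B_\eta(\Omega)$ for all $\eta\in\calM$, with equality for $\eta=m$. By Lemma \ref{contain}, a translate $E_v$ of $rK$ lies in $\Omega$. Finally, $\partial_rG(r,m)=0$ and Lemma \ref{equality} give
$$
v=2r^3\gamma(W,m)-r^2B_m(\Omega)=r^3\big(2F_{W,m}(K)-B_m(K)\big)=r^3|K|.
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $m,r,E_v$ from Lemma \ref{pressure}. Put $C=C_m$ and $K=K_m$, translated so that $E_v=rK$, and write $F=F_{W,m}$, $\gamma=\gamma(W,m)$. Since $h_{E_v}\le h_\Omega$ and $B_m(E_v)=B_m(\Omega)$, the measure $m=S_C-S_W$ is concentrated on $\{h_{E_v}=h_\Omega\}$.

Let $E$ be a set such that $rE\subset\Omega$, $|rE|=v$ and $P_W(rE)\le P_W(E_v)$. Then $|E|=|K|$, $B_m(E)\le B_m(K)$ and $P_W(E)\le P_W(K)$. Thus
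\begin{equation}\label{compare}
F(sE)\le F(sK)\le\gamma\qquad\text{for all }s>0,
\end{equation}
and the second inequality is an equality only for $s=1$.

(i) If $P_W(E)<P_W(K)$, then the first inequality in \eqref{compare} is strict for all $s$. This contradicts Theorem \ref{ineq}. Hence $E_v$ is a solution, and the sets $rE$ under consideration are exactly the solutions.

(ii) Let $\eta\in\calM$. Apply Theorem \ref{ineq} with $m+t\eta$ in place of $m$. By \eqref{dm} and \eqref{compare}, as $t\to0^+$,
$$
\gamma+tB_\eta(K)-o(t)\le\max_{s>0}\big(F(sK)+tsB_\eta(E)\big)=\gamma+tB_\eta(E)+o(t).
$$
So $B_\eta(K)\le B_\eta(E)$. By Lemma \ref{contain}, the closed convex hull of $E$ contains a translate of $K$. If $E$ is convex, it equals this translate, because $|E|=|K|$.

(iii) Let $L$ be a convex body whose support function is smooth on $\Sp$. By ellipticity, for small $t>0$ the function $\varphi-th_L$ is the support function of a convex body $W_t$ with the origin in its interior. We have $S_{W_t}=S_W-2tS(W,L)+t^2S_L$. Lemma \ref{derivative} and $m=S_C-S_W$ give
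\begin{align*}
\gamma(W_t,m)&\ge\gamma-t\Big(6V(C,W,L)+6V(W,W,L)+\int h_L\,dm\Big)-o(t)\\
&=\gamma-3tV(K,K,L)-o(t)=\gamma-tP_L(K)-o(t).
\end{align*}
On the other hand, Theorem \ref{ineq} for $W_t$ and \eqref{compare} give
$$
\gamma(W_t,m)\le\max_{s>0}\big(F(sK)-ts^2P_L(E)\big)=\gamma-tP_L(E)+o(t).
$$
Hence $P_L(E)\le P_L(K)$. Let $L$ converge to a translate $K'$ of $K$ which has the origin in its interior. We obtain
$$
P_{K'}(E)\le P_{K'}(K)=3|K|=3|K'|^{1/3}|E|^{2/3}.
$$
So $E$ gives equality in Wulff's inequality \eqref{wulff} for the body $K'$. It is therefore a translate of $K$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{concave}]
By continuity, it is enough to prove convexity along a segment $\xi_\tau$, $0\le\tau\le1$, which misses the origin. Recall that $\Lambda$ depends continuously on $M$, and note that the bound defining $R$ survives small $C^2$ perturbations. So we may replace $M$ by an arbitrarily small smooth perturbation.

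For fixed $\tau$, perturbations of $M$ move the jets of the height function $x\cdot\xi_\tau$ at finitely many distinct points freely and independently. By the multijet transversality theorem, we may therefore assume that this family of functions on $M$ is generic in the sense of Cerf \cite{C}. This means that it consists of Morse functions with distinct critical values, except at finitely many parameters, at each of which exactly one of the following events occurs.
\begin{enumerate}[(1)]
\item A pair of critical points is born or dies, at a height different from all other critical values.
\item The heights of exactly two nondegenerate critical points cross transversally.
\end{enumerate}

Between these parameters, Lemma \ref{morse} and the continuity of the $\lambda_j$ give $\Lambda=\sum_{x\in I}h_x$ for a fixed set $I$ of $g$ saddles. At a saddle, one eigenvalue of $A^{-1}$ is negative and the other is less than $R$. By \eqref{branch}, each function $R|\xi_\tau|-h_x(\xi_\tau)$ is convex. It remains to show that $\tau\mapsto\Lambda(\xi_\tau)$ has no convex corner at an exceptional parameter $\tau_0$.

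In case (1), on one side of $\tau_0$ there is no critical value near the height of the degenerate point. The $\lambda_j$ are continuous and are critical values, so none of them equals this height at $\tau_0$. Hence $I$ is the same on both sides, and $\Lambda(\xi_\tau)$ is smooth at $\tau_0$.

In case (2), let $x,y$ be the two points and let $t_0$ be their common height. By continuity, the number of elements of $I\cap\{x,y\}$ is the same on both sides of $\tau_0$, and the rest of $I$ does not change. So $I$ can change only if $x$ and $y$ are both saddles with outer normal $\xi_\tau/|\xi_\tau|$, exactly one of them belongs to $I$, and they exchange roles at $\tau_0$. The corresponding $\lambda_j$ then equals either $\min(h_x,h_y)$ or $\max(h_x,h_y)$ near $\tau_0$.

Suppose that it equals the maximum. Then the $1$-cell of $x$ closes a loop when it is attached before that of $y$, and the $1$-cell of $y$ closes a loop when it is attached before that of $x$. Fix a small $\delta>0$. For $\tau$ near $\tau_0$, the set $U_{t_0+\delta}$ and the attaching points of the two cells change only by an isotopy. Hence each of the two cells has both its ends in a single component of $U_{t_0+\delta}$. Both cells then close loops, in whichever order they are attached. So $x,y\in I$, a contradiction.

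Thus $\lambda_j=\min(h_x,h_y)$ near $\tau_0$, and the corner of $\Lambda$ is concave.
\end{proof}

\end{document}
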